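\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sn}{\mathbb S^n}
\newcommand{\bb}{\mathbf b}

\begin{document}
\title{Compactness and blowup for the generalized Yamabe problem of integral curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Schoen's compactness question for conformal metrics of constant integral curvature of any real order $\alpha\ge2$, $\alpha\ne n$. This includes the range $\alpha>n$, where the exponent is negative. On manifolds of positive Yamabe type other than the sphere, the set of all solutions is compact if $n\le18$. The same holds in every dimension if the manifold is locally conformally flat, or if its Weyl tensor nowhere vanishes to second order. Compactness fails for every order when $n\ge25$. It fails in dimension $24$ for all $\alpha>n$ and in dimension $23$ for large $\alpha$, so the critical dimension depends on the order.
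\end{abstract}
\maketitle

\section{Introduction}

Once a conformally invariant curvature equation is known to be solvable, one asks whether all its solutions obey a priori bounds. For the scalar curvature this is Schoen's compactness problem \cite{Sch}. Off the round sphere, the answer is yes for $n\le24$ by Khuri, Marques and Schoen \cite{KMS}, and no for $n\ge25$ by Brendle \cite{Br} and Brendle and Marques \cite{BM}.

For $Q$-curvatures of even order, see Wei and Zhao \cite{WZ}, Li and Xiong \cite{LX}, and Mazumdar and Premoselli \cite{MP}. Recently Gong, Kim and Wei \cite{GKW1,GKW2,GKW3} found the critical dimension for every even order less than $n$, assuming positivity of the Green's function and of the mass. For fractional orders there are results on the sphere \cite{JLX}, on certain conformally flat manifolds \cite{QR}, and on conformal infinities \cite{KMW}.

Zhu \cite{Z} introduced a curvature of arbitrary order $\alpha\ne n$ that needs neither a filling nor a higher order maximum principle. Let $(M^n,g)$, $n\ge3$, be closed and connected with positive Yamabe constant. Let $G$ be the Green's function of the conformal Laplacian $L_g$, normalized so that $G\sim d_g^{2-n}$. The metric $u^{4/(n-\alpha)}g$ has constant $\alpha$-curvature when, after scaling,
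\begin{equation}\label{eq}
u(x)=\kappa\int_M G(x,y)^{\theta}u(y)^p\,dV_g(y),\qquad
\theta=\frac{n-\alpha}{n-2},\quad p=\frac{n+\alpha}{n-\alpha}.
\end{equation}
We fix $\kappa$ so that $u=1$ is a solution on the round sphere $(\Sn,g_0)$. Solutions are always positive and continuous. For $\alpha=2$, \eqref{eq} is the Yamabe equation. In general it is the Euler--Lagrange equation of a Hardy--Littlewood--Sobolev inequality, reversed when $\alpha>n$ \cite{DZ}.

Han and Zhu \cite{HZ} solved \eqref{eq} on locally conformally flat manifolds. They asked for a blowup analysis in the case of negative power, where the usual local tools are missing. We give one for both signs of $p$ on general manifolds.

\begin{thm}\label{main1}
Let $\alpha\ge2$, $\alpha\ne n$, and let $(M^n,g)$ be as above and not conformally equivalent to $(\Sn,g_0)$. Assume one of the following:
\begin{enumerate}
\item[(i)] $n\le18$;
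\item[(ii)] $g$ is locally conformally flat;
\item[(iii)] $|W_g|+|\nabla W_g|>0$ on $M$, where $W_g$ is the Weyl tensor.
\end{enumerate}
Then for each $m$ there is a constant $C$ such that $\|u\|_{C^m}+\|1/u\|_{C^m}\le C$ for every solution of \eqref{eq}.
\end{thm}

No energy bound and no hypothesis on a mass is imposed. Some restriction on the dimension is necessary.

\begin{thm}\label{main2}
Let $\alpha\ge2$, $\alpha\ne n$, and assume one of the following:
\begin{enumerate}
\item[(i)] $n\ge25$;
\item[(ii)] $n=24$ and $\alpha>n$;
\item[(iii)] $n=23$ and $\alpha$ is sufficiently large.
\end{enumerate}
Then $\Sn$ carries a smooth metric, not conformally flat, for which \eqref{eq} has solutions $u_j$ with $\max u_j^p\to\infty$.
\end{thm}

For $\alpha=2$ both theorems are known. By \cite{KMS}, $25$ is the least dimension in which compactness fails for all $\alpha\ge2$. Parts (ii) and (iii) of Theorem \ref{main2} show that the critical dimension depends on $\alpha$ and can be lower than in the Yamabe problem. For the $Q$-curvatures it instead tends to infinity with the order \cite{GKW3}. For $\alpha>2$ we do not settle the dimensions $19\le n\le22$, nor the remaining orders when $n=23,24$. We do not treat $0<\alpha<2$.

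The proof has three ingredients. First, $u\mapsto u^p$ is convex both for $p>1$ and for $p<0$. Together with an $L^1$ estimate, this gives a Pohozaev inequality at the highest bubble, with no analysis of the other bubbles. A similar use of convexity, to isolate the bubbles on the Heisenberg group, appears in \cite{CR}.

Second, the leading term of that inequality comes from the second variation of the energy along transverse traceless (TT) tensors on $\Sn$. This point of view is due to Brendle \cite{Br07} and is developed systematically in \cite{GKW2,GKW3}. Here the energy is nonlocal and nonlinear in $G$. We estimate it uniformly in $\alpha$ by writing the variation of $G$ as an integral along hyperbolic geodesics, a device suggested by the physics literature \cite{HKPS}.

Third, we write the resulting quadratic form as $\sum\rho_k\omega_kq_kq_{k+1}$, where $q$ is a polynomial and only the bounded factors $\rho_k$ depend on $\alpha$. When $\rho_k=1$, Wilson polynomials make this form tridiagonal.

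We use two known theorems. Put $\nu=\frac{n-2}2$ and $\varphi_0=2/(1+|x|^2)$.
\begin{enumerate}
\item[(A)] Every solution of $u=\kappa\int_{\R^n}|x-y|^{\alpha-n}u^p\,dy$ is obtained from $U=\varphi_0^{(n-\alpha)/2}$ by a translation and a dilation $u\mapsto\lambda^{(n-\alpha)/2}u(\lambda\,\cdot)$. See \cite{CLO,Li} for $\alpha<n$ and \cite{Li} for $\alpha>n$.
\item[(B)] A complete scalar flat manifold that is asymptotically flat of order $>\nu$ has positive mass unless it is Euclidean. See \cite{SY1} for $n\le7$, \cite{SY2} in the locally conformally flat case, \cite{BHHSZ} for $n\le19$, and \cite{BW} in general.
\end{enumerate}

Section \ref{s2} studies \eqref{eq} near the round sphere, and Section \ref{s3} computes the quadratic form on polynomial tensors. Theorems \ref{main1} and \ref{main2} are proved in Sections \ref{s4} and \ref{s5}. Throughout, $c$ and $C$ are positive constants, $\chi$ is a radial cutoff equal to $1$ on $B_2$ and supported in $B_3$, and $\chi_R=\chi(\cdot/R)$.

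\section{The equation near the round sphere}\label{s2}

\subsection{Reduction}
Identify $x\in\R^n$ with $X=(X_0,\dots,X_n)\in\Sn$, where $X_0=1-\varphi_0$ and $X_i=\varphi_0x_i$. Let $K_0$ be the operator with kernel $\kappa|X-X'|^{\alpha-n}$. On spherical harmonics of degree $j$ it has the eigenvalue $\prod_{i<j}\frac{2i+n-\alpha}{2i+n+\alpha}$. Hence $K_0X_a=X_a/p$, and the $X_a$ span the kernel of $1-pK_0$.

Let $K$ have kernel $K_0(1+\eta)$, where $\eta\in L^\infty(\Sn\times\Sn)$ is small and possibly complex. The implicit function theorem gives a unique $(V,b)\in L^\infty\times\mathbb C^{n+1}$ near $(1,0)$, holomorphic in $\eta$, such that
\begin{equation}\label{red}
V=K(V^p)+b\cdot X,\qquad \int VX=0.
\end{equation}
Now let $m\in L^\infty$ be close to $p$, and suppose that $\phi-K(m\phi)+\tilde b\cdot X=F$ in $L^1$. Then
\begin{equation}\label{lin}
\|\phi\|_1+|\tilde b|\le C\Big(\|F\|_1+\Big|\int\phi X\Big|\Big),\qquad
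\tilde b_0=\int ZF+O\Big(\Big|\int\phi X\Big|\Big),
\end{equation}
where $\|Z-X_0/\int X_0^2\|_\infty\le C(\|\eta\|_\infty+\|m-p\|_\infty)$. Indeed, for $\eta=0$ and $m=p$ the map $(\phi,\tilde b)\mapsto(F,\int\phi X)$ is an isomorphism of $L^1\times\mathbb C^{n+1}$, and the general case is a small perturbation in operator norm.

Applying \eqref{lin} to the difference of two solutions of \eqref{red}, we get
\begin{equation}\label{diff}
|b-b'|\le C\iint K_0|\eta-\eta'|,\qquad b_0-b_0'=-\int Z\,(K-K')(V'^p).
\end{equation}

By a \emph{tensor} we mean a symmetric trace free field of endomorphisms. A tensor $h$ defines the conformal metrics $e^h$ on $\R^n$ and $g_0e^h$ on the punctured sphere, both with the standard volume forms. For $i\ge0$ put
\[
\varepsilon_i=\sum_{j\le3}2^{ij}\sup_{2^i\le1+|x|\le2^{i+2}}|\partial^jh|,\qquad
\varepsilon_i^*=\sum_{j\le i+2}\varepsilon_j,\qquad \|h\|=\sum_i\varepsilon_i .
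\]

\begin{lem}\label{green}
For $\|h\|$ small, the Green's function of $e^h$ is $G_h=|x-y|^{2-n}(1+r_h)$, where $h\mapsto r_h\in L^\infty$ extends holomorphically to complex $h$ and $r_0=0$. Put $\eta_h=(1+r_h)^\theta-1$ and $\bb(h)=b(\eta_h)$. If $h=h'$ on $B_R$, then
\begin{equation}\label{loc}
|\bb(h)-\bb(h')|\le CR^{2-n}.
\end{equation}
\end{lem}

\begin{proof}
Write $\langle y\rangle=1+|y|$. Let $\Gamma(x,y)$ interpolate, by a cutoff, between $|x-y|_{e^{h(y)}}^{2-n}$ for $|x-y|\le\langle y\rangle/8$ and $|x-y|^{2-n}$ for $|x-y|\ge\langle y\rangle/4$. Then $L_{e^h}\Gamma(\cdot,y)=c(\delta_y-E(\cdot,y))$, where
\[
|E(z,y)|\le C\varepsilon(z)\sum_{j=1,2}\langle z\rangle^{-j}|z-y|^{j-n}
\]
and $\varepsilon(z)$ is the sum of the $\varepsilon_i$ with $2^i$ comparable to $\langle z\rangle$. The integral of $\langle z\rangle^{-j}|z-y|^{j-n}$ over any dyadic annulus is bounded uniformly in $y$. Separating the cases $|z-y|\le|z-x|$ and $|z-y|>|z-x|$, we obtain
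\[
\int|x-z|^{2-n}|E(z,y)|\,dz\le C\|h\|\,|x-y|^{2-n}.
\]
So the series $G_h=\Gamma+\Gamma*E+\Gamma*E*E+\cdots$ converges and has the stated properties.

Let $h=h'$ on $B_R$ and $|x|,|y|\le R/2$. The resolvent identity and interior estimates give $|G_h-G_{h'}|(x,y)\le C\int_{|z|>R}|z|^{2-2n}dz\le CR^{2-n}$. Hence, for all $x$ and $y$,
\[
|\eta_h-\eta_{h'}|\le CR^{2-n}(\langle x\rangle^{n-2}+\langle y\rangle^{n-2}).
\]
Since $\langle x\rangle^{n-2}\in L^1(\Sn)$, \eqref{loc} follows from \eqref{diff}.
\end{proof}

The same construction on $\Sn$ shows that $\eta_h$ depends analytically on any small smooth tensor $h$ on $\Sn$.

\subsection{Second variation}
Call $h$ \emph{pure gauge} if it is the trace free part of a Lie derivative of the metric. The orthogonal complement of these tensors in $L^2(\Sn)$ is the space $\bigoplus_{k\ge2}\mathcal T_k$ of TT tensors. The elements of $\mathcal T_k$ are the restrictions of the trace free tensors $h_X$ on $\R^{n+1}$ whose entries are homogeneous harmonic polynomials of degree $k$ and which satisfy $h_X(X,\cdot)=0$. They form the irreducible $O(n+1)$-module of highest weight $(k,2)$, on which
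\[
-\Delta=\Lambda_k-2,\qquad\Lambda_k=k(k+n-1).
\]
Let $\Pi_k$ be the orthogonal projection onto $\mathcal T_k$, and let $\Pi=\sum\Pi_k$. Set
\[
\beta=\frac{2(n-1)(\alpha-2)}{n\alpha},\quad P=\frac{n(\alpha-4)}{(n+2)(n+\alpha)},\quad
P'=\frac{n(n+\alpha-2)}{(n+\alpha)(n+\alpha+2)} .
\]

\begin{prop}\label{second}
There are numbers
\begin{equation}\label{sk}
s_k=\beta(1+P\sigma_k-P'\sigma_k'),\qquad |\sigma_k|\le1,\quad 0\le\sigma_k'\le1,\quad \sigma_2\ge\frac n{n+3},
\end{equation}
with the following property. Let $\mu_k=\Lambda_k+(n-2)s_k$, $D=x\cdot\partial$, and
\[
B(h,h')=\sum_k\mu_k\langle\Pi_kh,\Pi_kh'\rangle,\quad Q_0(h)=B(Dh,h),\quad Q_i(h)=B(\partial_ih,h).
\]
If $h$ is smooth, compactly supported and $\|h\|$ is small, then for $0\le a\le n$
\begin{equation}\label{exp}
\bb_a(h)=-c\,\theta\,Q_a(h)+O\Big(\sum_i2^{(2-n)i}(\varepsilon_i^*)^3\Big).
\end{equation}
\end{prop}

Since $|P|+P'\le\frac{|\alpha-4|+n}{n+\alpha}\le1$, we have
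\begin{equation}\label{sbar}
0\le s_k\le\bar s:=\beta(1+|P|)<4 .
\end{equation}
In particular $B$ is nonnegative, and bounded on $H^1(\Sn)$. We write $Q=Q_0$.

\begin{proof}
{\bf Step 1: the energy.} For a small smooth tensor $h$ on $\Sn$, let $K=K_0(1+\eta_h)$ and
\[
\mathcal J(h,f)=\frac12\int fKf-\frac p{p+1}\int f^{(p+1)/p},\qquad \mathcal E(h)=\mathcal J(h,V^p).
\]
At $f=V^p$ we have $\partial_f\mathcal J=-b\cdot X$. Pull back $g_0e^h$ by the flow $\Psi_t$ of a vector field $Y$, and write the result as $\varphi_t^2g_0e^{h_t}$. Then $\mathcal J$ is unchanged if $(h,f)$ is replaced by $(h_t,\varphi_t^{(n+\alpha)/2}f\circ\Psi_t)$. Differentiating at $t=0$ gives
\begin{equation}\label{KW}
d\mathcal E_h[\dot h]=\int(b\cdot X)\Big(Yf+\frac{n+\alpha}{2n}f\operatorname{div}Y-d_hf[\dot h]\Big).
\end{equation}

By $O(n+1)$-invariance, $d\mathcal E_0=0$. Let $D_a$ be the Lie derivative along $\nabla X_a$, so that $D_0=D$. With $sh$ in place of $h$ and $Y=\nabla X_a$, \eqref{KW} reads $d\mathcal E_{sh}[sD_ah]=-cb_a+O(s|b|)$. Therefore
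\begin{equation}\label{b2}
\bb_a(sh)=-cs^2\,d^2\mathcal E_0(h,D_ah)+O(s^3).
\end{equation}
For arbitrary $Y$, \eqref{KW} now shows that pure gauge tensors lie in the kernel of $d^2\mathcal E_0$. By Schur's lemma, $d^2\mathcal E_0$ is diagonal on $\bigoplus\mathcal T_k$. Since $\nabla X_i-\partial_i$ is a Killing field of $g_0$, we may replace $D_i$ by $\partial_i$ in \eqref{b2}.

Fix $h\in\mathcal T_k$ such that $|h|^2$ has mean $1$. The module $\mathcal T_k$ does not occur in $L^2(\Sn)$, so the first variation of $V$ vanishes. Expand the Green's function of $g_0e^{sh}$ as $G_0+sG_1+s^2G_2+\cdots$. Up to a constant factor, $G_0=t^{-\nu}$ with $t=|X-X'|^2/4$. Put $\gamma=\frac{\alpha-2}2\ge0$ and $G_1=-\nu aG_0$. Then $d^2\mathcal E_0(h,h)$ is a positive multiple of $\theta\mathcal B$, where
\begin{equation}\label{calB}
\mathcal B=\iint t^\gamma G_2-\frac{\gamma\nu}2\iint t^\gamma a^2G_0 .
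\end{equation}
The conformal Laplacian expands with
\[
L_0=-\Delta+\nu(\nu+1),\quad L_1=h^{ij}\nabla_i\nabla_j,\quad
L_2=-\tfrac12\operatorname{div}(h^2\nabla\,\cdot)+\tfrac{\nu(\nu+1)}{n(n-1)}R_2 .
\]
By the second variation formula for the total scalar curvature, $R_2$ has mean $-\Lambda_k/4$.

\smallskip
{\bf Step 2: the first variation of $G$.} Fix the pole $X'$, and let $\phi(X)=h_X(X',X')$. On $\Sn$ we have $\phi=4t(1-t)h_{rr}$, where $r$ is the distance to $X'$. In stereographic coordinates $z$ with $X'=\infty$, the equation $L_0G_1=-L_1G_0$ becomes $-\Delta_za=\frac n2\phi$.

Let $\Phi(z,\zeta)$ be the harmonic extension of $\phi$ to the hyperbolic upper half space, so that $\Delta_z\Phi=-\Phi_{\zeta\zeta}+\frac{n-1}\zeta\Phi_\zeta$. In the Klein model,
\[
\Phi=F_k(|X|^2)\phi(X),\qquad
F_k=\frac{{}_2F_1(\frac k2,\frac{k+1}2;k+\frac{n+1}2;\,\cdot\,)}{{}_2F_1(\frac k2,\frac{k+1}2;k+\frac{n+1}2;1)} .
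\]
Thus $0<F_k\le1$, $F_2\ge F_2(0)=\frac n{n+3}$, and $\Phi=O(\zeta^{-4})$ as $\zeta\to\infty$. Integration by parts shows that $\frac12\int_0^\infty\Phi\,\zeta\,d\zeta$ solves the equation for $a$.

In the Klein model the vertical line over $z$ is the chord $X^s=X'+s(X-X')$. Along it, $\zeta\,d\zeta=-ds/(2ts^2)$ and $\phi(X^s)=s^2h_{X^s}(X-X',X-X')$. Hence
\begin{equation}\label{xray}
a=(1-t)\int_0^1F_k(|X^s|^2)\,|X^s|^{k-2}\,h(e_s,e_s)\,ds ,
\end{equation}
where $e_s$ is the unit tangent at $X^s/|X^s|$ to the great circle through $X$ and $X'$. This is the right solution: two bounded solutions differ by a constant, and both $G_1$ and the product of \eqref{xray} with $G_0$ have integral zero.

Write $\langle\cdot\rangle_t$ for the mean over all pairs $(X,X')$ with a given value of $t$. For each $s$ the vector $e_s$ is uniformly distributed in the unit tangent bundle, so $\langle h(e_s,e_s)^2\rangle_t=\varrho:=\frac2{n(n+2)}$. By Minkowski's inequality,
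\begin{equation}\label{mink}
\langle a^2\rangle_t\le(1-t)^2\varrho,\qquad|\langle ah_{rr}\rangle_t|\le(1-t)\varrho .
\end{equation}
For $k=2$, $h_X=W(X,\cdot,X,\cdot)$ for an algebraic Weyl tensor $W$ on $\R^{n+1}$. Then $h(e_s,e_s)=h_{rr}$ for all $s$, and $\langle ah_{rr}\rangle_t\ge\frac n{n+3}(1-t)\varrho$.

\smallskip
{\bf Step 3: the eigenvalues.} Let $\psi(t)=L_0^{-1}t^\gamma$, which is $C^2$ on $\Sn$. On functions of $t$,
\[
L_0=-t(1-t)\partial_t^2-(\nu+1)(1-2t)\partial_t+\nu(\nu+1).
\]
Differentiating twice, we see that $\psi''=O(1/t)$ solves the same equation in dimension $n+4$, with right side $\gamma(\gamma-1)t^{\gamma-2}$. By the maximum principle $\psi''$ does not change sign.

Note that $G_0\,dV=c(1-t)^\nu dt$ on functions of $t$. With integrals over $(0,1)$, put
\begin{gather*}
I=\int t^\gamma(1-t)^\nu,\qquad I_2=\int t^\gamma(1-t)^{\nu+2},\\
J=\nu(\nu+1)\int\psi\,(1-t)^\nu,\qquad T=\nu\int\psi''\,t(1-t)^{\nu+2}.
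\end{gather*}
We have $\int t^\gamma G_2=-\int(G_1L_1\psi+G_0L_2\psi)$ and $L_1\psi=t(1-t)\psi''h_{rr}$. Integration over the pole replaces $h^2$ by $\frac1n\mathrm{Id}$ and $R_2$ by its mean. By \eqref{calB} and \eqref{mink}, $\mathcal B$ is a positive multiple of
\[
\frac{\Lambda_kJ}{4n(n-1)}+\frac{J-I}{2n}+\varrho\Big(T\sigma_k-\frac{\gamma\nu}2I_2\sigma_k'\Big),
\]
with $\sigma_k,\sigma'_k$ bounded as in \eqref{sk}. So $d^2\mathcal E_0=c\,\theta B$, where
\begin{equation}\label{sk2}
(n-2)s_k=\frac{2(n-1)}J\Big(J-I+\frac{2T\sigma_k-\gamma\nu I_2\sigma_k'}{\nu+2}\Big).
\end{equation}

It remains to evaluate the integrals. Let $m=\gamma+\nu+1$. Since $L_0t^{\gamma+1}=m(m+1)t^{\gamma+1}-m(\gamma+1)t^\gamma$, the ratio $J/I$ increases by $\frac{\nu(\nu+1)}{m(m+1)}$ when $\gamma$ increases by $1$. As $\gamma\to\infty$, $\psi/I$ tends to $(1-t)^{-\nu}/\nu$, a multiple of the Green's function with pole at $-X'$. So $J/I\to\nu+1$, and hence
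\[
J=\frac{(\nu+1)(\gamma+1)}mI .
\]
Next, $(1-t)^{\nu+1}(t\psi'+\nu\psi)=\int_t^1s^\gamma(1-s)^\nu ds$. Evaluating at $t=0$ gives $\nu\psi(0)=I$. Integrating gives $2\int\psi\,(1-t)^{\nu+1}=\frac J\nu-\frac{\gamma+1}{m+1}I$. Two integrations by parts then yield
\[
T=I+(\nu+2)J-\nu(\nu+2)(\nu+3)\int\psi\,(1-t)^{\nu+1}=\frac{\nu(\nu+1)\gamma(\gamma-1)}{2m(m+1)}I .
\]
Finally $I_2=\frac{(\nu+1)(\nu+2)}{(m+1)(m+2)}I$. With these values \eqref{sk2} becomes \eqref{sk}.

\smallskip
{\bf Step 4: the remainder.} Let $h^i=\chi_{2^i}h$ and $h^{-1}=0$. The function $z\mapsto\bb(zh^i)-\bb(zh^{i-1})$ is holomorphic for $|z|<c/\varepsilon_i^*$, and by \eqref{loc} it is bounded there by $C2^{(2-n)i}$. By Cauchy's estimates, its value at $z=1$ differs from that of its second order Taylor polynomial by at most $C2^{(2-n)i}(\varepsilon_i^*)^3$. Summing over $i$ and using \eqref{b2}, we obtain \eqref{exp}.
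\end{proof}

\section{The quadratic form on polynomial tensors}\label{s3}

In this section $n\ge6$. A polynomial tensor $H$ of degree $d\le\nu$ lies in $L^2(\Sn)$. If $d<\nu$, then $\chi_RH\to H$ and $D(\chi_RH)\to DH$ in $H^1(\Sn)$, and $Q_a(\chi_RH)\to Q_a(H)$ as $R\to\infty$.

\subsection{Action of the dilation}
Under $O(n)$, the space $\mathcal T_k$ splits without multiplicity into the types $(\ell,j)$ with $2\le\ell\le k$ and $0\le j\le2$. Thus the TT tensors have an orthonormal basis made of \emph{strings} $(e_k)_{k\ge\ell}$, $e_k\in\mathcal T_k$, one for each vector of an orthonormal basis of each type.

The operator $\Pi X_0$ commutes with $O(n)$ and maps $\mathcal T_k$ into $\mathcal T_{k-1}\oplus\mathcal T_{k+1}$. After a choice of signs, $\Pi X_0e_k=x_ke_{k+1}+x_{k-1}e_{k-1}$ with $x_k\ge0$. The $D_a$ preserve pure gauge tensors, so we may let them act on the quotient $\bigoplus\mathcal T_k$. Since $D=\nabla_{\nabla X_0}=\frac12([\Delta,X_0]+nX_0)$,
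\[
De_k=-kx_ke_{k+1}+(k+n-1)x_{k-1}e_{k-1}.
\]

To find $g_k=k(k+n)x_k^2$, consider the rotations $M_i=[D,D_i]$, $1\le i\le n$. They satisfy $[D,M_i]=D_i$, so
\[
\Big[D,\Big[D,\sum M_i^2\Big]\Big]=2\sum M_i^2+2\sum D_i^2 .
\]
On $e_k$ we have $D^2+\sum D_i^2=\Delta=2-\Lambda_k$. The Casimir operators of $O(n+1)$ and $O(n)$ give $-\sum M_i^2=\Lambda_k+2(n-1)-C_{\ell j}$, where $C_{\ell j}=\ell(\ell+n-2)+j(j+n-4)$. The diagonal entries of the commutator identity are therefore
\[
(2k+n+1)g_k-(2k+n-3)g_{k-1}=2\Lambda_k+2(n-2)-C_{\ell j},\qquad g_{\ell-1}=0 .
\]
The solution is $g_k=a_ka'_{k+1}$, where
\[
a_k=\frac{(k+\ell+n-1)(k-j+2)}{2k+n-1},\qquad a_k'=\frac{(k-\ell)(k+j+n-3)}{2k+n-1}.
\]

Put $d_0=a_k-a_k'=\ell+2-j$. Define $w_\ell=1$, $w_{k+1}=a_kw_k/((k+n)x_k)$, and
\[
\omega_k=k(k+n)x_kw_kw_{k+1}=ka_kw_k^2=(k+n)a'_{k+1}w_{k+1}^2 .
\]
Then $w_k^2\sim ck^{2d_0-n-1}$. If a tensor has coefficients $w_kq_k$ in the string, $D$ acts by
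\begin{equation}\label{Dq}
(Dq)_k=a_kq_{k+1}-a_k'q_{k-1}.
\end{equation}
The reflection $k\mapsto1-n-k$ fixes $\Lambda_k$ and exchanges $a_k$ with $-a_k'$. So \eqref{Dq} preserves polynomials in $\Lambda_k$. It is triangular on them, with eigenvalue $d_0+2m$ in degree $m$.

\begin{lem}\label{poly}
Let $H$ be a homogeneous polynomial tensor of degree $d\le\nu$.
\begin{enumerate}
\item[(a)] In each string, either $q=0$, or $d=d_0+2m$ with $m\ge0$ and $q$ is a polynomial of exact degree $m$ in $\Lambda_k$.
\item[(b)] $\Pi H=0$ if and only if $H$ is pure gauge for a polynomial vector field.
\item[(c)] Let $W\ne0$ be an algebraic Weyl tensor on $\R^n$ and $H_W=W(x,\cdot,x,\cdot)$. For $2m+2\le\nu$, the tensors $\Pi(|x|^{2m}H_W)$ are nonzero and lie in one string of type $(2,2)$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\Pi H=0$, then $H$ is pure gauge for a vector field which is smooth on $\R^n$ by ellipticity, and we take its Taylor polynomial. The converse follows by cutting off the vector field. This proves (b).

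For (a), note that $Dq=dq$ determines $q$ from $q_\ell$. So it suffices to show that $q=0$ unless $d\in\{d_0,d_0+2,\dots\}$. The action of $-\mathrm{Id}$ forces $d\equiv d_0\bmod2$. For $d<d_0$, Pieri's rule shows that the type $(\ell,j)$ occurs among tensors of degree $d$ only for
\[
(j,d)=(1,\ell-1),\ (0,\ell-2),\ (0,\ell),
\]
with multiplicities $1,1,2$. It occurs with the same multiplicities among vector fields of degree $d+1$. None of these fields is conformal Killing, because $\ell\ge2$. So all these tensors are pure gauge.

For (c), the tensor $\varphi_0^2H_W$ lies in $\mathcal T_2$ and has positive inner product with $|x|^{2m}H_W$.
\end{proof}

Now let $H$ have degree $<\nu$, and put $N=\frac n2-d_0$. In each string $q$ is a polynomial with $2\deg q<N-1$. Summation by parts shows that the string contributes $\sum x_kw_kw_{k+1}((k+n)\mu_k-k\mu_{k+1})q_kq_{k+1}$ to $Q(H)$. This equals
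\begin{equation}\label{Qsum}
(n-2)\sum_{k\ge\ell}\rho_k\omega_kq_kq_{k+1},\qquad \rho_k=1+\frac{s_k}k-\frac{s_{k+1}}{k+n}.
\end{equation}

\subsection{Tridiagonal form}
Put $\langle q,q\rangle=\sum w_k^2q_k^2$ and $z_k=\Lambda_k-\Lambda_\ell$, and let
\[
(\mathcal Sq)_k=ka_k(q_k-q_{k+1})+(k+n-1)a_k'(q_k-q_{k-1}).
\]
Since $\omega_k+\omega_{k-1}=w_k^2(z_k+d_0\ell)$, we have
\begin{equation}\label{tri}
\sum\omega_k(q_{k+1}-q_k)^2=\langle\mathcal Sq,q\rangle,\qquad
2\sum\omega_kq_kq_{k+1}=\langle(z+d_0\ell-\mathcal S)q,q\rangle .
\end{equation}
In the variable $k+\frac{n-1}2$, the operator $-\frac12\mathcal S$ is Wilson's difference operator with parameters $\ell+\frac{n-1}2$, $2-j-\frac{n-1}2$, $-\frac{n-1}2$, $\frac12$. Let $\mathsf W_m$ be its eigenpolynomial of degree $m$ with value $1$ at $k=\ell$. By \cite[Section 9.1]{KLS},
\begin{equation}\label{rec}
\begin{gathered}
\mathcal S\mathsf W_m=2m(N-m)\mathsf W_m,\\
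z\mathsf W_m=-A_m\mathsf W_{m+1}+(A_m+C_m)\mathsf W_m-C_m\mathsf W_{m-1},
\end{gathered}
\end{equation}
where
\begin{align*}
A_m&=\frac{(N-m)(m+d_0)(m+\ell)(m+\ell+\frac n2)}{(N-2m)(N-2m-1)},\\
C_m&=\frac{m(n+j-2-m)(\frac n2+j-2-m)(\frac n2-m)}{(N-2m+1)(N-2m)} .
\end{align*}
By the symmetry of $\mathcal S$, $\mathsf W_m\perp\mathsf W_{m'}$ whenever $m\ne m'$ and $m+m'<N$. Hence, in the degrees that we use, both forms in \eqref{tri} are tridiagonal in this basis, and $A_m\|\mathsf W_{m+1}\|^2=C_{m+1}\|\mathsf W_m\|^2$.

\section{Case of compactness}\label{s4}

\subsection{Positivity of the quadratic form}

\begin{prop}\label{pos}
Let $H$ be a polynomial tensor of degree $<\nu$ with $\Pi H\ne0$. If $n\le18$, or if $\deg H\le3$, then $Q(H)>0$.
\end{prop}

\begin{proof}
Tensors of degree $\le1$ are pure gauge, so $n\ge7$. We work in one string. By \eqref{sbar}, $\rho_-\le\rho_k\le3$ with $\rho_-=\frac{n-2}{n+2}$. Thus \eqref{Qsum} is positive for nonzero constant $q$, which settles the case $\deg H\le3$.

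Let $n\le18$ and $\deg q\ge1$. Then $3<N\le7$, $n\ge11$ and $\deg q\le2$. The negative part of $q_kq_{k+1}$ is at most $\frac14(q_{k+1}-q_k)^2$. So by \eqref{tri},
\[
\sum\rho_k\omega_kq_kq_{k+1}\ge\frac{\rho_-}2\langle(z+d_0\ell-\tau\mathcal S)q,q\rangle,\qquad\tau=\frac{2n+2}{n-2}\le\frac83 .
\]
The pivots of this tridiagonal form are $\pi_0=A_0+d_0\ell$ and
\[
\pi_m=A_m+d_0\ell-2\tau m(N-m)+C_mu_{m-1},\qquad u_m=1-A_m/\pi_m .
\]
Clearly $\pi_0,u_0>0$. Also $\pi_1>0$, because
\[
\frac{A_1}{N-1}\ge\frac{9(N+5)}{(N-2)(N-3)}\ge\frac{27}5>2\tau .
\]

The pivot $\pi_2$ is needed only if $N>5$. This leaves the type $(2,2)$ with $15\le n\le18$, and the types $(3,2)$ and $(2,1)$ with $n=17,18$. In these cases $\tau\le\frac52$, and
\[
C_1u_0\ge\frac{(N+1)^2}{N-2}\ge12,\qquad A_1\ge32,\qquad A_2\ge173,\qquad C_2\le0.76A_2 .
\]
Hence $\pi_1-A_1\ge4-30+12=-14$, so $u_1\ge-\frac79$. Therefore
\[
\pi_2\ge173\big(1-\tfrac79\cdot0.76\big)+4-50>0.\qedhere
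\]
\end{proof}

\subsection{Blowup analysis}
Suppose that $u_i$ solve \eqref{eq} and that $\max u_i^p=u_i^p(\xi_i')\to\infty$, with $\xi_i'\to\xi_\infty$. We pass to subsequences freely.

Let $d_*=\lfloor\nu\rfloor$. For $\xi$ near $\xi_\infty$, choose a chart centered at $\xi$ and a conformal metric $g_\xi$, both smooth in $\xi$, such that $g_\xi(\xi)=g(\xi)$ and $g_\xi=e^{h_\xi}$ in the chart, where
\[
h_\xi=\sum_{2\le d\le d_*}H_{\xi,d}+O(|x|^{d_*+1}).
\]
We require each homogeneous term $H_{\xi,d}$ to lie in a fixed complement of the pure gauge polynomials. This is achieved by successive polynomial changes of coordinates. If $g$ is locally conformally flat, we take $h_\xi=0$. From now on $u_i$ and $G$ refer to the metric $g_\xi$.

Fix a small $\delta>0$. We write $o_\delta(1)$ for quantities that are uniformly small with $\delta$, and $o(1)$ for limits as $i\to\infty$ with $\delta$ fixed. Given $(\xi,\lambda)$, put $R=\delta/\lambda$, $\Omega=B_R\subset\Sn$, and
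\[
h=\chi_R\,h_\xi(\lambda\,\cdot),\qquad v=(\lambda/\varphi_0)^{(n-\alpha)/2}u_i(\lambda\,\cdot).
\]
Then $\|h\|\le C\delta$. Define $\eta$ by
\[
1+\eta=\big(\lambda^{n-2}|x-y|^{n-2}G(\lambda x,\lambda y)\big)^\theta\quad\text{on }\Omega\times\Omega,
\]
and $\eta=\eta_h$ elsewhere. Then $\|\eta\|_\infty=o_\delta(1)$. With $K=K_0(1+\eta)$, equation \eqref{eq} reads, on $\Omega$,
\begin{equation}\label{veq}
v=K(1_\Omega v^p)+v_{\rm ext},\qquad
v_{\rm ext}=1_\Omega\,\kappa\Big(\frac\lambda{\varphi_0}\Big)^{\frac{n-\alpha}2}\int_{M\setminus B_\delta}G(\lambda x,\cdot)^\theta u_i^p .
\end{equation}

\begin{prop}\label{blow}
For each small $\delta$ there are $\xi_i\to\xi_\infty$ and $\lambda_i\to0$ for which $\theta\,b_0(\eta)\ge-C_\delta\lambda_i^n$.
\end{prop}

\begin{proof}
{\bf Step 1: the limit.} In the chart at $\xi_i'$, let $\hat u_i=(\lambda_i')^{(n-\alpha)/2}u_i(\lambda_i'\,\cdot)$, with $\lambda_i'\to0$ chosen so that $\hat u_i(0)=U(0)$. Then $\hat u_i^p\le C$.

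In terms of the rescaled distance $d$, the kernel is comparable to $d^{\alpha-n}$ and its gradient is $O(d^{\alpha-n-1})$. The equation at $0$ bounds $\int(1+d(0,\cdot))^{\alpha-n}\hat u_i^p$. So on compact sets the contribution of $\{d(0,\cdot)>r\}$ to $\hat u_i$ has gradient $O(1/r)$, and the remaining contribution is equicontinuous. Hence $\hat u_i\to\hat u>0$ locally uniformly, where
\[
\hat u=\kappa\int_{\R^n}|x-y|^{\alpha-n}\hat u^p\,dy+c_0,\qquad c_0\ge0 .
\]

If $\alpha<n$, finiteness of the integral forces $c_0=0$. If $\alpha>n$, then $\hat u$ is comparable to $(1+|x|)^{\alpha-n}$. We compute $\int\hat u^p\,x\cdot\nabla\hat u$ first by parts, and then from the equation by symmetrization. This gives
\[
\frac{\alpha-n}2\int\hat u^{p+1}=\frac{\alpha-n}2\int\hat u^p(\hat u-c_0),
\]
so again $c_0=0$. Since $\hat u^p$ is maximal at $0$, (A) gives $\hat u=U$.

\smallskip
{\bf Step 2: the parameters.} Let $\xi$ have coordinates $\lambda_i'y$, and let $\lambda=e^t\lambda_i'$, with $(t,y)$ small. We have $\hat u_i\le C(1+|x|)^{\max(\alpha-n,0)}$. Hence $1_\Omega v$ converges in $L^1(\Sn)$, uniformly in $(t,y)$, to $e^{t(n-\alpha)/2}U(y+e^tx)/U(x)$. The derivatives of this limit at $(t,y)=0$ are nonzero multiples of the $X_a$. By degree theory there are $(t_i,y_i)\to0$ for which
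\[
\int_\Omega vX=0 .
\]
This defines $(\xi_i,\lambda_i)$. Moreover $v\to1$ locally uniformly on $\R^n$.

\smallskip
{\bf Step 3: the sign.} Let $(V,b)$ solve \eqref{red} for this $\eta$. Put
\[
\phi=1_\Omega(v-V),\qquad\mathcal R=1_\Omega(v^p-V^p-pV^{p-1}\phi).
\]
By convexity $\mathcal R\ge0$. Subtracting \eqref{red} from \eqref{veq}, we get on all of $\Sn$
\[
\phi-K(pV^{p-1}\phi)+b\cdot X=K\mathcal R+v_{\rm ext}+e,
\]
where
\[
e=-1_\Omega K(1_{\Omega^c}V^p)-1_{\Omega^c}\big(K(pV^{p-1}\phi+\mathcal R)-b\cdot X\big).
\]
Since $|\Omega^c|\le C_\delta\lambda^n$, we have $|\int\phi X|\le C_\delta\lambda^n$ and
\[
\|e\|_1\le C_\delta\lambda^n+o(1)(\|\phi\|_1+\|\mathcal R\|_1+|b|).
\]
Let $\mathfrak m=\|\mathcal R\|_1+\|v_{\rm ext}\|_1$. By \eqref{lin},
\begin{equation}\label{b0}
\|\phi\|_1\le C\mathfrak m+C_\delta\lambda^n,\qquad
b_0=\int Z(K\mathcal R+v_{\rm ext})+o(1)\mathfrak m+O_\delta(\lambda^n).
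\end{equation}

The kernel $K$ is symmetric, and $pKZ=cX_0+o_\delta(1)$ uniformly. On $\{X_0\le\frac12\}$ we have $\mathcal R\le C\phi^2\le(o_\delta(1)+o(1))|\phi|$. Therefore
\[
p\int ZK\mathcal R\ge c\|\mathcal R\|_1-(o_\delta(1)+o(1))\|\phi\|_1 .
\]
The function $v_{\rm ext}$ is a positive superposition of the functions
\[
1_\Omega\,\varphi_0^{(\alpha-n)/2}\big(G(\lambda x,y)/G(0,y)\big)^\theta,\qquad y\in M\setminus B_\delta .
\]
These converge in $L^1(\Sn)$, uniformly in $y$, to $\varphi_0^{(\alpha-n)/2}$. This limit is a positive multiple of $K_0(\cdot,X')$ with $X'=(1,0,\dots,0)$. Since $pK_0X_0=X_0$, it follows that $p\int Zv_{\rm ext}\ge c\|v_{\rm ext}\|_1$.

Now \eqref{b0} gives $pb_0\ge c\,\mathfrak m-C_\delta\lambda^n$. As $p$ and $\theta$ have the same sign, the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{main1}}
Suppose that $u^p$ is not uniformly bounded. Take $(\xi,\lambda)=(\xi_i,\lambda_i)$ from Proposition \ref{blow}.

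Let $\tilde G$ be the Green's function of $e^{\chi_\delta h_\xi}$ on $\R^n$. On $B_{2\delta}\times B_{2\delta}$, the difference $S=G-\tilde G$ solves the homogeneous equation in each variable. So it is smooth there, and it depends continuously on $\xi$. Let $S_\delta$ be its value at $(0,0)$ for $\xi=\xi_\infty$. On $\Omega\times\Omega$,
\[
\eta-\eta_h=\theta\lambda^{n-2}|x-y|^{n-2}S(\lambda x,\lambda y)(1+o_\delta(1)).
\]
Differentiating $\iint U^p(x)U^p(y)|x-y|^{\alpha-2}$ under dilations of $U$ shows that
\[
(n+\alpha)\iint X_0K_0|x-y|^{n-2}=(n-2)\iint K_0|x-y|^{n-2}>0 .
\]
So \eqref{diff}, dominated convergence and Proposition \ref{blow} give, for some $c_*>0$,
\begin{equation}\label{poh}
-\theta^{-1}\bb_0(h)+(c_*+o_\delta(1))S_\delta\lambda^{n-2}\le o(\lambda^{n-2}).
\end{equation}

\smallskip
{\bf The local term.} Write $h=\chi_R(H+H')+h''$, where
\[
H=\sum_{d<\nu}\lambda^dH_{\xi,d},\qquad H'=\lambda^\nu H_{\xi,\nu},
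\]
and $H'=0$ if $n$ is odd. Let $|\cdot|$ be a fixed norm on polynomials, let $\|\cdot\|_B$ be the seminorm of $B$, and put $\mathcal N=|H|^2+\|\chi_RH'\|_B^2$. We claim that for large $i$, with constants independent of $\delta$,
\begin{equation}\label{low}
-\theta^{-1}\bb_0(h)\ge c\,\mathcal N-C\delta\lambda^{n-2}.
\end{equation}

First, $Q(H)\ge c|H|^2$. In case (i) this is Proposition \ref{pos}, and in case (ii) $H=0$. In case (iii) we may assume $n\ge19$. Then $H_{\xi_\infty,2}$ and $H_{\xi_\infty,3}$ do not both vanish, so the terms of degree $\ge4$ are $o(|H|)$, and Proposition \ref{pos} applies again. It follows that $Q(\chi_RH)\ge c|H|^2$.

Next, if $H'\ne0$, then $\sum\mu_k\|\Pi_kH'\|^2=\infty$ by Lemma \ref{poly}, since its terms are comparable to $1/k$. By Fatou's lemma and compactness, $|H'|=o(\|\chi_RH'\|_B)$. Now $D(\chi_RH')-\nu\chi_RH'=(D\chi_R)H'$ has $H^1$ norm $O(|H'|)$. Thus
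\[
Q(\chi_RH')=(\nu+o(1))\|\chi_RH'\|_B^2 .
\]
The tensors $\chi_RH'/\|\chi_RH'\|_B$ tend to $0$ in $L^2$, hence weakly with respect to $B$. The tensors $\chi_RH/|H|$ and $D(\chi_RH)/|H|$ stay in a compact subset of $H^1$. So the mixed terms between $H$ and $H'$ are $o(\mathcal N)$.

Finally, $2d_*+2\ge n-1$, so
\[
\|h''\|_{H^1}^2+\|Dh''\|_{H^1}^2\le C\sum_{2^l\le8R}2^{(2-n)l}(2^l\lambda)^{2d_*+2}\le C\delta\lambda^{n-2}.
\]
Hence $Q(h)\ge c\,\mathcal N-C\delta\lambda^{n-2}$. In the remainder of \eqref{exp}, $\varepsilon_l^*$ is constant for $2^l\ge8R$. For smaller $l$, we bound one factor $\varepsilon_l^*$ by $C2^l\lambda$ and the other two through the decomposition of $h$. The remainder is then at most $C\delta(|H|^2+|H'|^2+\lambda^{n-2})$. This proves \eqref{low}.

By \eqref{poh} and \eqref{low}, $\mathcal N=O(\lambda^{n-2})$. So $H_{\xi_i,d}\to0$ for all $d\le d_*$, that is,
\[
h_{\xi_\infty}=O(|x|^{d_*+1}).
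\]
The same two inequalities give $S_\delta\le C\delta$ for all small $\delta$.

\smallskip
{\bf The mass.} Take $\xi=\xi_\infty$ and $\nu<\tau<\min(d_*+1,n-2)$, and use the inverted coordinates $y=x/|x|^2$. The tensor $\chi_\delta h_\xi$ becomes a tensor $\check h$ on $\R^n$ that tends to $0$ in the weighted space $C^3_{-\tau}$ as $\delta\to0$.

The function $\tilde w=|x|^{n-2}\tilde G(0,x)$ is bounded, solves $L_{e^{\check h}}\tilde w=0$, and tends to $1$ at infinity. By the weighted elliptic theory, $\tilde w-1\to0$ in $C^2_{-\tau}$. The mass is continuous along scalar flat metrics in this topology \cite[Section 9]{LP}. So the mass of $\tilde w^{4/(n-2)}e^{\check h}$ tends to $0$ with $\delta$.

Near infinity, the scalar flat metric $\hat g=G(\xi,\cdot)^{4/(n-2)}g_\xi$ on $M\setminus\{\xi\}$ equals
\[
\big(\tilde w+S_\delta|y|^{2-n}+O(|y|^{1-n})\big)^{4/(n-2)}e^{\check h}.
\]
So $\hat g$ is asymptotically flat of order $\tau$, and its mass is $c\lim_{\delta\to0}S_\delta\le0$. By (B), $\hat g$ is Euclidean. Then $(M,g)$ is conformally equivalent to the round sphere, a contradiction.

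\smallskip
We have shown that $u^p\le C$ for all solutions. If $\alpha>n$, this bounds $u$ from below, and \eqref{eq} bounds it from above. If $\alpha<n$, then \eqref{eq} gives $\max u\ge c$ and equicontinuity. Hence $\int u^p\ge c$, and so $u\ge c$.

In local coordinates $|\partial_x^j\partial_z^l\,G(x,x+z)^\theta|\le C|z|^{\alpha-n-|l|}$. So $G^\theta$ is the kernel of a pseudodifferential operator of negative order, and the $C^m$ bounds follow by bootstrapping. \qed

\section{Case of noncompactness}\label{s5}

\subsection{A negative direction}

\begin{prop}\label{neg}
Under the assumptions of Theorem \ref{main2}, there is a polynomial $f$ of degree at most $4$ such that $Q(f(|x|^2)H_W)<0$ for every algebraic Weyl tensor $W\ne0$.
\end{prop}

\begin{proof}
Here $\nu>10$. By Lemma \ref{poly}, it suffices to make \eqref{Qsum} negative for the type $(2,2)$ and some $q$ of degree $4$. For this type,
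\[
z_k=(k-2)(k+n+1),\qquad\omega_2=4,\qquad\frac{\omega_k}{\omega_{k-1}}=\frac{k^2(k+n+1)}{(k-2)(k+n-1)^2}.
\]
For integers $3<k_1<k_2<k_3$, take
\[
q=\Big(1-\frac{29}{20}\frac z{z_3}\Big)\prod_{i=1}^3\Big(1-\frac z{z_{k_i}}\Big).
\]
Then $q_2=1$, $q_3<0$, and $t_k:=\omega_kq_kq_{k+1}/(4|q_3|)\ge0$ for all $k\ge3$. Put $\Sigma_0=\sum_{k\ge3}t_k$ and $\Sigma_1=\sum_{k\ge3}t_k/k$. By \eqref{sbar}, it is enough to show that
\begin{equation}\label{crit}
\Sigma_0+\bar s\Big(\Sigma_1+\frac1{n+2}\Big)<1+\frac{s_2}2 .
\end{equation}

The number $\Sigma_0$ is rational and is given by a finite computation. Four applications of \eqref{rec} give the expansion $q=\sum_{m\le4}y_m\mathsf W_m$. By \eqref{tri}, with $y_5=0$,
\[
8|q_3|(\Sigma_0-1)=\sum_{m\le4}\|\mathsf W_m\|^2\Big[\big(A_m+C_m+4-2m(N-m)\big)y_m^2-2C_{m+1}y_my_{m+1}\Big].
\]
Here $\|\mathsf W_0\|^2=\frac{n^2(n+1)}{(n+3)(n-2)(n-4)}$ by Dougall's ${}_5F_4$ sum. To bound $\Sigma_1$, we add the terms with $k\le k_2$ and use $1/k\le1/(k_2+1)$ for the others. The results follow, with $y_m$ and $\Sigma_0$ rounded.
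\[
\begin{array}{c|c|ccccc|c|c}
n&k_1,k_2,k_3&y_0&y_1&y_2&y_3&y_4&\Sigma_0&\Sigma_1\le\\ \hline
25&6,13,37&.76375&.18932&.03934&.00691&.00069&0.768&0.19\\
24&6,13,37&.75290&.19463&.04297&.00844&.00105&1.075&0.22\\
23&6,15,62&.73877&.20110&.05031&.00925&.00057&1.533&0.28
\end{array}
\]

\smallskip
{\bf Case of $n=23$.} As $\alpha\to\infty$, we have $\beta\to\frac{44}{23}$, $P\to\frac{23}{25}$ and $P'\to0$. By \eqref{sk}, $\bar s<3.68$ and $s_2>3.46$ for large $\alpha$. Then \eqref{crit} follows from $1.54+3.68\cdot0.32<2.73$.

\smallskip
{\bf Case of $n=24$.} For $\alpha>24$ we have $\beta>1.75$, $P>0.384$ and $P'<0.46$. By \eqref{sk},
\[
\frac{s_2}2-0.26\,\bar s\ge\beta\Big(0.24+0.184P-\frac{P'}2\Big)>0.14 .
\]
This gives \eqref{crit}.

\smallskip
{\bf Case of $n\ge25$.} Keep $(k_1,k_2,k_3)=(6,13,37)$. For $k\ge3$, the quantity $z_k/z_3$ is nonincreasing in $n$. So is the contribution of each of the other three factors of $q$ to $q_kq_{k+1}/|q_2q_3|$, since its dependence on $n$ is
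\[
\frac{(k+k_i+n-1)(k+k_i+n)}{(k_i+n+1)(k_i+n+2)} .
\]
The ratios $\omega_k/\omega_{k-1}$ and the product $(n+2)\omega_3/\omega_2$ also decrease in $n$. Therefore $(n+2)t_k$ is nonincreasing in $n$. By the first row of the table, the left side of \eqref{crit} is at most $\frac{27}{n+2}(0.78+\frac{\bar s}4)$. As $s_2\ge0$, it suffices to prove
\begin{equation}\label{last}
\frac{\bar s}4-\frac{s_2}2<\frac{n+2}{27}-0.78 .
\end{equation}

By \eqref{sk}, the left side of \eqref{last} is at most $\beta(\frac{P'}2-\frac14)+\frac34\beta\max(-P,0)$. The second term vanishes for $\alpha\ge4$. For $\alpha<4$ it is at most $\frac{(\alpha-2)(4-\alpha)}{18\alpha}<0.02$. Since $P'\le\frac n{n+\alpha+4}$, the first term is at most
\[
\frac{(n-6)(\alpha-2)}{2\alpha(\alpha+29)}\le\frac{n-6}{96}.
\]
For $n\ge25$ we have $\frac{n-6}{96}+0.8<\frac{n+2}{27}$, which gives \eqref{last}.
\end{proof}

\subsection{Proof of Theorem \ref{main2}}

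{\bf A regular zero of $\mathbf Q=(Q_0,\dots,Q_n)$.} With indices modulo $n$, let $W^l$ be the Weyl tensor whose only nonzero components are the sectional curvatures $1,-1,1,-1$ of the coordinate planes
\[
(l+1,l+2),\quad(l+2,l+3),\quad(l+3,l+4),\quad(l+4,l+1).
\]
These $n$ tensors are linearly independent and invariant under the coordinate reflections. Put $H^l=H_{W^l}$ and $H_*=\sum_lx_lH^l$. The average of $\partial_iH_*$ over the group generated by these reflections is $H^i$. Since linear tensors are pure gauge, the derivative of $Q_i$ at $H_*$ in the direction $H^l$ is $B(H^i,H^l)$. This matrix is positive definite by Lemma \ref{poly}(c). In particular $H_*$ is not pure gauge, and $Q_0(H_*)=3B(H_*,H_*)>0$.

Let $H$ be an even polynomial tensor. By parity, $Q_0(H_*+H)=Q_0(H_*)+Q_0(H)$, and $Q_i(H_*+H)$ is linear in $H$ for $i\ge1$. The space of Weyl tensors has dimension greater than $n$. So Proposition \ref{neg} provides $H=f(|x|^2)H_W$ with $Q_0(H)<0$ and $Q_i(H_*+H)=0$ for all $i\ge1$. After scaling $H$, we have $\mathbf Q(H_*+H)=0$.

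The derivative of $\mathbf Q$ at this point is invertible on the span of $H,H^1,\dots,H^n$. Hence there is a continuous family $H(\tau)$, with $\tau$ in a small closed ball $\mathbb B\subset\R^{n+1}$, such that
\[
\mathbf Q(H(\tau))=\tau .
\]
Each $H(\tau)$ has degree $\le10$, vanishes at $0$, and has cubic part $H_*$.

\smallskip
{\bf Gluing.} As in \cite{Br}, we place small copies of these polynomials at a sequence of points. For $j\ge j_0$ let
\[
\xi_j=(1/j,0,\dots,0),\quad r_j=\frac1{100j^2},\quad R_j=2^j,\quad\lambda_j=\frac{r_j}{R_j},\quad\epsilon_j=R_j^{-10-1/4}.
\]
Given $(\tau_j)\in\prod_j\mathbb B$, define
\[
h=\sum_{j\ge j_0}\epsilon_j\,\chi\Big(\frac{x-\xi_j}{r_j}\Big)\,H(\tau_j)\Big(\frac{x-\xi_j}{\lambda_j}\Big).
\]
The supports are disjoint, and the $j$-th term has $C^m$ norm at most $C_m2^{-j/4}j^{2m}$. So $h$ is smooth, and it is small in $C^3$ when $j_0$ is large.

The tensor $h_j=h(\xi_j+\lambda_j\,\cdot)$ satisfies $\|h_j\|\le C\|h\|_{C^3}$, because $h(\xi_j)=0$. It agrees with $\epsilon_j\chi_{R_j}H(\tau_j)$ on $B_{R_j}$. Since $n\ge23$, we have $R_j^{2-n}=o(\epsilon_j^2)$. For the tensor $\epsilon_j\chi_{R_j}H(\tau_j)$, the remainder in \eqref{exp} is $O(\epsilon_j^2R_j^{-1/4})$. Thus \eqref{loc} and \eqref{exp} give
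\[
\bb(h_j)=-c\,\theta\epsilon_j^2\,(\tau_j+o(1))\quad\text{as }j\to\infty,
\]
uniformly in all the parameters.

For $j_0$ large, the map $(\tau_j)\mapsto\big(\tau_j+\bb(h_j)/(c\,\theta\epsilon_j^2)\big)$ therefore sends $\prod_j\mathbb B$ into itself. It is continuous in the product topology. By the Schauder--Tychonoff theorem it has a fixed point, at which $\bb(h_j)=0$ for every $j\ge j_0$.

By \eqref{red} and conformal covariance, each $j$ then gives a solution $u_j$ of \eqref{eq} for $g=g_0e^h$. Since $V$ is close to $1$, we have $\max u_j^p\ge c\lambda_j^{-(n+\alpha)/2}\to\infty$.

Finally, suppose that $g$ were conformally flat. Letting $j\to\infty$, we find that the linearized Weyl tensor of some $H(\tau)$ vanishes. The same then holds for its cubic part $H_*$, for $\partial_1H_*$, and by averaging for $H^1$. But the linearized Weyl tensor of $H^1$ is a nonzero multiple of $W^1$. \qed

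\begin{rem}
Formula \eqref{Qsum} shows why the dimension matters. For large $n$ the weight $\omega_k$ concentrates at $k=2$, so one sign change of $q$ between $k=2$ and $k=3$ makes the form negative. For large $\alpha$ the factor $\rho_2$ enlarges this term, and the critical dimension drops. To decide the dimensions left open here by this method, one needs finer information on $s_3,s_4,\dots$ or a finer use of \eqref{Qsum}.
\end{rem}

\begin{thebibliography}{99}
\bibitem{BHHSZ} Y. Bi, T. Hao, S. He, Y. Shi, J. Zhu, A proof for the Riemannian positive mass theorem up to dimension 19, arXiv:2603.02769.
\bibitem{Br07} S. Brendle, Convergence of the Yamabe flow in dimension 6 and higher, Invent. Math. 170 (2007).
\bibitem{Br} S. Brendle, Blow-up phenomena for the Yamabe equation, J. Amer. Math. Soc. 21 (2008).
\bibitem{BM} S. Brendle, F. C. Marques, Blow-up phenomena for the Yamabe equation II, J. Differential Geom. 81 (2009).
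\bibitem{BW} S. Brendle, Y. Wang, A dimension descent scheme for the positive mass theorem in arbitrary dimension, arXiv:2604.08473.
\bibitem{CLO} W. Chen, C. Li, B. Ou, Classification of solutions for an integral equation, Comm. Pure Appl. Math. 59 (2006).
\bibitem{DZ} J. Dou, M. Zhu, Reversed Hardy--Littlewood--Sobolev inequality, arXiv:1309.1974.
\bibitem{GKW1} L. Gong, S. Kim, J. Wei, Compactness and non-compactness theorems of the fourth- and sixth-order constant $Q$-curvature problems, arXiv:2502.14237.
\bibitem{GKW2} L. Gong, S. Kim, J. Wei, Noncompactness for the constant $Q_{2N}$-curvature problem, arXiv:2610.07992.
\bibitem{GKW3} L. Gong, S. Kim, J. Wei, An ambient metric framework for sharp compactness of the constant $Q_{2N}$-curvature problem, arXiv:2611.06551.
\bibitem{HZ} Y. Han, M. Zhu, Hardy--Littlewood--Sobolev inequalities on compact Riemannian manifolds and applications, arXiv:1502.02097.
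\bibitem{HKPS} E. Hijano, P. Kraus, E. Perlmutter, R. Snively, Witten diagrams revisited: the AdS geometry of conformal blocks, arXiv:1508.00501.
\bibitem{JLX} T. Jin, Y. Y. Li, J. Xiong, The Nirenberg problem and its generalizations: a unified approach, arXiv:1411.5743.
\bibitem{KMS} M. A. Khuri, F. C. Marques, R. M. Schoen, A compactness theorem for the Yamabe problem, J. Differential Geom. 81 (2009).
\bibitem{KMW} S. Kim, M. Musso, J. Wei, A non-compactness result on the fractional Yamabe problem in large dimensions, J. Funct. Anal. 273 (2017).
\bibitem{KLS} R. Koekoek, P. A. Lesky, R. F. Swarttouw, Hypergeometric Orthogonal Polynomials and Their $q$-Analogues, Springer, 2010.
\bibitem{LP} J. M. Lee, T. H. Parker, The Yamabe problem, Bull. Amer. Math. Soc. 17 (1987).
\bibitem{Li} Y. Y. Li, Remark on some conformally invariant integral equations: the method of moving spheres, J. Eur. Math. Soc. 6 (2004).
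\bibitem{LX} Y. Y. Li, J. Xiong, Compactness of conformal metrics with constant $Q$-curvature I, Adv. Math. 345 (2019).
\bibitem{MP} S. Mazumdar, B. Premoselli, Compactness of conformal metrics with constant $Q$-curvature of higher order, arXiv:2510.00888.
\bibitem{QR} J. Qing, D. Raske, On positive solutions to semilinear conformally invariant equations on locally conformally flat manifolds, Int. Math. Res. Not. (2006).
\bibitem{Sch} R. Schoen, On the number of constant scalar curvature metrics in a conformal class, in: Differential Geometry, Longman, 1991.
\bibitem{SY1} R. Schoen, S.-T. Yau, On the proof of the positive mass conjecture in general relativity, Comm. Math. Phys. 65 (1979); R. Schoen, Lecture Notes in Math. 1365 (1989), 120--154.
\bibitem{SY2} R. Schoen, S.-T. Yau, Conformally flat manifolds, Kleinian groups and scalar curvature, Invent. Math. 92 (1988).
\bibitem{WZ} J. Wei, C. Zhao, Non-compactness of the prescribed $Q$-curvature problem in large dimensions, Calc. Var. Partial Differential Equations 46 (2013).
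\bibitem{Z} M. Zhu, Prescribing integral curvature equation, arXiv:1407.2967.
\bibitem{CR} Global classification and asymptotics for the CR Yamabe equation with an isolated singularity, preprint, arXiv:2612.26787.
\end{thebibliography}
\end{document}
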